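# Zero sets, cyclic vectors and invariant subspaces of the Dirichlet space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the zero sequences, inner divisors and boundary zero sets of the classical Dirichlet space by the convergence of one capacitary series over dyadic arcs. We also describe the invariant subspace generated by an arbitrary function $f$. It is determined by the inner factor of $f$, its boundary zero set, and a family of arcs computed from $\log|f|$. This gives a necessary and sufficient condition for cyclicity. In particular the Brown–Shields conjecture, recently disproved in general, is true whenever $\log|f|\in L^p$ for some $p>1$.

## 1. Introduction

The Dirichlet space $\mathcal D$ consists of the functions $f$ analytic in the unit disc with $D(f)=\frac1\pi\int|f'|^2\,dA<\infty$. We write $[f]$ for the closure of the polynomial multiples of $f$, and call $f$ *cyclic* if $[f]=\mathcal D$. The set where $f$ has radial limit zero is $Z(f)$. *Polar* means of outer logarithmic capacity zero, and *q.e.* means outside a polar set.

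### 1.1. Previous results

**Zero sets.** The problem goes back to Carleson [C1, C2]. Shapiro and Shields [SS] proved that $\sum1/|\log(1-|z_n|)|<\infty$ suffices for $(z_n)$ to be a zero sequence. This is the best condition on the moduli alone [NRS].

On the circle, Maz'ya and Havin [MH] gave a capacitary sufficient condition for uniqueness, and Malliavin [Mall] gave a criterion through a specially defined capacity. The description of uniqueness sets is posed as a problem in [HK].

The known necessary and sufficient conditions for interior zeros involve auxiliary analytic functions. The criteria derived from Carleson's formula [C3] and its Besov space analogues require an unknown outer function; see Bøe [B], Pau–Peláez [PP] and Reijonen [Re, §4]. The recent criterion of Borichev, El-Fallah and Kellay [BEK] uses the extremal functions of all initial segments of the sequence.

**Invariant subspaces.** Every closed shift-invariant subspace has the form $[f]$ [R, RSh]. Richter and Sundberg [RS2] reduced the description of $[f]$ to the case of outer $f$. Brown and Shields [BS, Questions 11 and 12] asked whether $[f]$ is then defined by q.e. vanishing on a set, and whether an outer $f$ with polar $Z(f)$ must be cyclic.

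Cyclicity was proved for countable or suitably thin zero sets [HS, EKR], and under Dirichlet-type conditions on iterated logarithms of $f$ [AR]. Chen, Fang and Guo [CFG] have now answered both questions negatively, and Malman [Malm] exhibited smooth counterexamples.

### 1.2. Saturated families

We identify the circle with $\mathbb T=\mathbb R/\mathbb Z$, with distance $|x-y|$. An *arc* always means a dyadic arc $[j2^{-n},(j+1)2^{-n})$. The mean of $h$ over $J$ is $h_J$.

Let $\mathcal F$ be a family of arcs and let $E\subset\mathbb T$. Their *relative capacity* in an arc $I$ is
$$c_{\mathcal F,E}(I)=\inf\sum_{J\subset I}w_J^2 .$$
The infimum is over weights $w_J\ge0$ such that
$$\sum_{J_0\subset J\subset I}w_J\ge1\quad(J_0\in\mathcal F,\ J_0\subset I),\qquad \sum_{x\in J\subset I}w_J\ge1\quad(x\in E\cap I).$$
This is the usual tree model of logarithmic capacity [BP], with $I$ rescaled to unit size. It lies in $[0,1]$. Put
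$$W_{\mathcal F,E}(J)=\sum_{I\subsetneq J}|I|\,c_{\mathcal F,E}(I).$$

**Fix $a\in(0,1)$.** All results hold for every choice of $a$. Call $\mathcal F$ *$E$-saturated* if
$$W_{\mathcal F,E}(J)>|J|^a\quad\Longrightarrow\quad J\in\mathcal F .$$
Since $W$ increases with $\mathcal F$, intersections of saturated families are saturated. So every family $\mathcal A$ lies in a smallest $E$-saturated family, denoted $\operatorname{Sat}_E(\mathcal A)$.

### 1.3. New results

For an inner function $\Theta$ with zeros $z_n$ and singular measure $\mu_s$, put $\mu=\sum(1-|z_n|)\delta_{z_n}+\mu_s$ and
$$\mathcal A_\Theta=\{J:\mu(Q_J)>|J|/2\},\qquad Q_J=\{re^{2\pi ix}:x\in J,\ 1-|J|\le r\le1\}.$$

**Theorem A.** *Let $\Theta$ be inner and let $E\subset\mathbb T$.*

1. *There is a nonzero $f\in\mathcal D\cap\Theta H^2$ vanishing q.e. on $E$ if and only if*
$$\sum_I|I|\,c_{\mathcal F,E}(I)<\infty,\qquad\text{where }\mathcal F=\operatorname{Sat}_E(\mathcal A_\Theta).$$
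2. *Let $1<p<\infty$. There is such an $f$ with $\log|f|\in L^p(\mathbb T)$ if and only if*
$$\sum_I|I|\,c_{\mathcal A_\Theta,E}(I)\,\log^{p-1}\frac1{|I|}<\infty .$$

*In both cases $f$ can be chosen bounded, with inner factor exactly $\Theta$.*

For zero sequences the criterion is an elementary recursion. If $E=\emptyset$ and $\mathcal F$ is finite, then $c(I)=0$ when $I$ contains no member of $\mathcal F$, and $c(I)=1$ when $I\in\mathcal F$. Otherwise
$$c(I)=\frac{c(I_-)+c(I_+)}{1+c(I_-)+c(I_+)},$$
where $I_\pm$ are the halves of $I$. Thus for finitely many zeros, one pass from small arcs to large ones computes both the saturation and the series. For infinitely many zeros the series is the increasing limit of these numbers, because $c$ is continuous under increasing unions, by weak compactness in $\ell^2$. Section 7 shows that saturation cannot be omitted in part 1.

For $0\ne f\in\mathcal D$ define
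$$\mathcal A_t(f)=\Big\{J:\ |J|\le2^{-t},\ \int_J\log^+\frac1{|f|}>|J|^a\Big\},\qquad \mathcal G(f)=\bigcap_{t\ge1}\operatorname{Sat}_\emptyset\big(\mathcal A_t(f)\big).$$
We call the members of $\mathcal G(f)$ the *ghost arcs* of $f$. They are the arcs that saturation produces from arbitrarily fine concentrations of $\log|f|$.

**Theorem B.** *Let $0\ne f\in\mathcal D$ have inner factor $\Theta$. A function $g\in\mathcal D$ belongs to $[f]$ if and only if*

1. *$g\in\Theta H^2$;*
2. *$g=0$ q.e. on $Z(f)$;*
3. *$\sup_{\mathcal P}\sum_{J\in\mathcal P}(|g|_J)^2<\infty$, where $\mathcal P$ runs over the families of pairwise disjoint ghost arcs of $f$.*

*Every nonzero closed shift-invariant subspace of $\mathcal D$ has this form.*

Sums like those in condition 3 obstruct cyclicity in the examples of [CFG, §11] and [Malm]. Theorem B identifies the relevant arcs for every $f$ and shows that there is no further obstruction.

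**Corollary C.** *A function $f\in\mathcal D$ is cyclic if and only if it is outer, $Z(f)$ is polar, and $\mathcal G(f)=\emptyset$.*

**Corollary D.** *Let $f\in\mathcal D$ have inner factor $\Theta$. Suppose that $\log|f|\in L^p(\mathbb T)$ for some $p>1$, or merely that $\int_J\log^+(1/|f|)=O(|J|^\alpha)$ for some $\alpha>0$. Then*
$$[f]=\{g\in\mathcal D\cap\Theta H^2:\ g=0\text{ q.e. on }Z(f)\}.$$
*In particular, such an $f$ is cyclic if and only if it is outer and $Z(f)$ is polar.*

Every nonzero $f\in\mathcal D$ has $\log|f|\in L^1$, so the range $p>1$ is sharp by [CFG].

The main new tool is Proposition 5, which constructs analytic minorants of real functions of finite energy.

## 2. Preliminaries

Let $3J$ and $5J$ be the sets of points within distance $|J|$ and $2|J|$ of $J$. Let $\hat J$ be the parent of $J$. With $\Phi(s,t)=(s^2-t^2)\log(s/t)$, set
$$\mathcal E_I(h)=\iint_{I\times I}\frac{(h(x)-h(y))^2}{|x-y|^2}\,dx\,dy,\qquad \mathcal C_I(h)=\iint_{I\times I}\frac{\Phi(h(x),h(y))}{|x-y|^2}\,dx\,dy .$$
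We omit the subscript when $I=\mathbb T$. We have $\mathcal E_I\le\mathcal C_I$. For both functionals, the value at $\max(h_1,h_2)$ or $\min(h_1,h_2)$ is at most the sum of the values at $h_1$ and $h_2$.

Let $\mathcal H$ be the real Sobolev space $H^{1/2}(\mathbb T)$, with squared norm $\|h\|_2^2+\mathcal E(h)$. Let $O_h$ be the outer function with boundary modulus $h$. We use the following known facts.

**(F1) Carleson's formula** [C3; EKMR]. If $0\le h\in L^2$ and $\log h\in L^1$, then
$$D(\Theta O_h)\asymp\mathcal C(h)+\int h^2V,\qquad V(x)=\int\frac{d\mu(w)}{|e^{2\pi ix}-w|^2},$$
where both sides may be infinite.

**(F2) Richter–Sundberg** [RS1, RS2; EKMR]. Let $f,g\in\mathcal D$, with $f\neq0$.

- If $|g|\le C|f|$ in the disc, then $g\in[f]$.
- If $f$ has inner factor $\Theta$, then $[f]=[O_{|f|}]\cap\Theta H^2$. Also $[O_{|f|}]=[O_{\min(1,|f|)}]$.
- If $f$ is bounded and outer, then $[f^N]=[f]$ for every integer $N\ge1$.

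**(F3) Potential theory** [AH; EKMR; BP]. Each $h\in\mathcal H$ has a quasi-continuous representative, which we always use. It is q.e. the limit of the means $h_J$ as $J$ shrinks to $x$. For $f\in\mathcal D$, radial limits give this representative. Inequalities that hold a.e. between such representatives hold q.e. Norm convergence implies q.e. convergence of a subsequence. The capacity of an open set is comparable to the least $\|e\|_{\mathcal H}^2$ among functions $e\ge0$ with $e\ge1$ a.e. on it. Finally, $E\cap I$ is polar if and only if $c_{\emptyset,E}(I)=0$.

We also need two elementary estimates. Let $d_J(h)$ be the maximum of $|h_J-h_{J'}|$, where $J'$ runs over the two halves of $J$ and its two neighbours of the same length. Then
$$\sum_Jd_J(h)^2\lesssim\mathcal E(h),\qquad \sum_{J\subsetneq I}|h_J-h_{\hat J}|^2\lesssim\mathcal E_I(h).\tag{1}$$
For the first inequality, use $d_J^2\lesssim|J|^{-2}\iint_{3J\times3J}(h(x)-h(y))^2$ and $\sum_{J:\,x,y\in3J}|J|^{-2}\lesssim|x-y|^{-2}$. For the second, integrate over the disjoint rectangles $J_-\times J_+$ with $J\subset I$.

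Next let $\chi_J=\min\big(1,(2-\operatorname{dist}(\cdot,J)/|J|)_+\big)$. This function equals $1$ on $3J$ and $0$ off $5J$. If $U=\sum_{|J|\le2^{-n}}w_J\chi_J$ with $w_J\geq0$, then
$$\mathcal E(U)+2^n\|U\|_2^2\lesssim\sum w_J^2.\tag{2}$$
Indeed, let $U_j$ be the part of the sum with $|J|=2^{-j}$, and let $A_j$ be the $\ell^2$ norm of its coefficients. Then $\|U_j\|_2\lesssim2^{-j/2}A_j$ and $\|U_j'\|_2\lesssim2^{j/2}A_j$. By Parseval's identity, for $j\le k$,
$$|\mathcal E(U_j,U_k)|\lesssim\|U_j'\|_2\|U_k\|_2\lesssim2^{(j-k)/2}A_jA_k .$$
Summing gives (2). When $w\in\ell^2$ the series converges in $\mathcal H$, so its pointwise sum is quasi-continuous.

## 3. From functions to families and back

Call $\rho\geq0$ *superadditive* if $\sum\rho(J)\le\rho(I)<\infty$ for every family of disjoint arcs $J\subset I$.

**Lemma 1.** *Let $h=|g|$, where $0\ne g\in\mathcal D$ vanishes q.e. on $E$. Let $\rho$ be superadditive, and put*
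$$\sigma(J)=\mathcal C_J(h)+\rho(J),\qquad\mathcal F^\sigma=\{J:h_J^2\le\sigma(J)\}.$$
*Write $c$ and $W$ for the quantities attached to $(\mathcal F^\sigma,E)$. For every arc $J$, every $m\ge1$ and every $\lambda>0$,*
$$\sum_{I\subset J,\ |I|=2^{-m}|J|}|I|c(I)\lesssim2^{-m}|J|\frac{\sigma(J)}{\lambda^2}+|\{x\in J:h(x)<2\lambda\}|,\tag{3}$$
$$W(J)+\int_J\log^+\frac{h_J}{2h}\le C_0|J|\frac{\sigma(J)}{h_J^2},\tag{4}$$
*with absolute constants. Consequently, with $\delta_*=C_0^{-1/(1-a)}$, the family $\mathcal F^\sigma\cup\{J:|J|>\delta_*\}$ is $E$-saturated, and its series $W(\mathbb T)$ is finite.*

*Proof.* Fix $I$. Give each $J\subsetneq I$ the weight $|h_J-h_{\hat J}|/h_I$. Add $h_J/h_I$ if $J$ is maximal among the members of $\mathcal F^\sigma$ contained in $I$. By telescoping and (F3), all constraints defining $c(I)$ hold, except on a polar subset of $E$. That subset can be accommodated by adding weights of arbitrarily small $\ell^2$ norm. By (1) and superadditivity,
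$$c(I)\lesssim\sigma(I)/h_I^2.$$
Use this bound when $h_I\ge\lambda$. When $h_I<\lambda$, use $c(I)\le1$ and the fact that $h<2\lambda$ on at least half of $I$. This proves (3).

Take $\lambda=2^{-m/4}h_J/4$ in (3) and sum over $m$. We get
$$W(J)\lesssim|J|\frac{\sigma(J)}{h_J^2}+\int_J\log^+\frac{h_J}{2h}.$$
The function $\Phi$ is convex in $s$, since $\Phi_{ss}=3+(t/s)^2-\log((t/s)^2)>0$. Jensen's inequality gives
$$\frac34h_J^2\int_J\log^+\frac{h_J}{2h}\le\int_J\Phi(h_J,h(y))\,dy\le\frac1{|J|}\iint_{J\times J}\Phi(h(x),h(y))\,dx\,dy\le|J|\,\mathcal C_J(h).$$
This proves (4).

If $J\notin\mathcal F^\sigma$ and $|J|\le\delta_*$, then $W(J)\le C_0|J|\le|J|^a$. Adding the finitely many arcs longer than $\delta_*$ does not change $c(I)$ for $|I|\le\delta_*$. The last assertion follows. ∎

**Lemma 2.** *Given $\mathcal F$ and $E$, write $c=c_{\mathcal F,E}$. There are functions $0\le\eta_n\le1$, $n\geq1$, with the following properties, where $R_m=\sum_{n>m}4^{-n}\eta_n$ for $m\ge0$.*

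*(a) $\mathcal E(\eta_n)\lesssim2^n$ and $\eta_n=0$ q.e. on $E$. Also $\eta_n=0$ on $3J$ whenever $J\in\mathcal F$ and $|J|\le2^{-n}$. Hence $\mathcal E(R_m)\lesssim1$, and $R_m\le|J|^2/3$ on $3J$ for every $J\in\mathcal F$.*

*(b) If $|J|\ge2^{-n}$, then $|J\cap\{\eta_n<1/2\}|\lesssim\sum_{I\subset5J,\ |I|=2^{-n}}|I|c(I)$.*

*(c) For $k\ge m$, we have $\log(1/R_m)\lesssim k+1+\sum_{n>k}\mathbf 1_{\{\eta_n<1/2\}}$.*

*(d) Suppose that $\mathcal F$ is $E$-saturated and $|J|\le2^{-m-2}$. Then either $J\subset3J'$ for some $J'\in\mathcal F$ with $|J'|=2|J|$, or $\int_J\log(1/R_m)\le C_a|J|^a$.*

*Proof.* For each $I$ of length $2^{-n}$ choose admissible weights with $\sum_{J\subset I}w_J^2\le2c(I)$. If $c(I)=0$, use zero weights instead; in that case $I$ contains no member of $\mathcal F$ and $E\cap I$ is polar. Put
$$U_I=\sum_{J\subset I}w_J\chi_J,\qquad\eta_n=\Big(1-\sum_{|I|=2^{-n}}U_I\Big)_+ .$$

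The constraints and (2) give (a). Each $U_I$ is supported in $5I$ and satisfies $\|U_I\|_2^2\lesssim|I|c(I)$, so Chebyshev's inequality gives (b). For (c), consider the first $n>k$ with $\eta_n(x)\ge1/2$.

For (d), consider $\hat J$ and its two neighbours. These arcs $J'$ cover $5J$ up to endpoints, and each satisfies $J\subset3J'$. If none belongs to $\mathcal F$, then each has $W(J')\le|J'|^a$. Apply (b) and (c) with $2^{-k}=|J|$:
$$\int_J\log(1/R_m)\lesssim(k+1)|J|+\sum_{J'}W(J')\le C_a|J|^a.\qquad∎$$

The next lemma is the standard spectral synthesis argument for real Dirichlet forms.

**Lemma 3.** *Let $0\le\varphi\le\gamma\le1$ belong to $\mathcal H$. Suppose that $\log\varphi\in L^1$ and that $\gamma=0$ q.e. on $\{\varphi=0\}$. For every $\varepsilon>0$ there is $\gamma'$ with $\varphi\le\gamma'\le\gamma$ and $\gamma'/\varphi\in L^\infty$ such that*
$$\mathcal E(\gamma')\le\mathcal E(\varphi)+2\mathcal E(\gamma)+1,\qquad\|\gamma-\gamma'\|_2^2\le\|\log(\gamma/\gamma')\|_1\le\varepsilon.$$

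*Proof.* Choose open sets $\Omega_j$ with capacities tending to zero such that, on $\mathbb T\setminus\Omega_j$, both functions are continuous and $\varphi=0$ implies $\gamma=0$. Choose $e_j\ge0$ with $e_j\ge1$ a.e. on $\Omega_j$ and $e_j\to0$ in $\mathcal H$. Put
$$\gamma'=\max(\varphi,\ \gamma-e_j-1/j).$$
Almost everywhere outside the compact set $\{x\notin\Omega_j:\gamma(x)\ge1/j\}$ we have $\gamma'=\varphi$. On that set $\varphi$ is bounded below, so $\gamma'/\varphi$ is bounded.

The energy bound holds for large $j$. Also $\gamma'\to\gamma$ in measure and $0\le\log(\gamma/\gamma')\le\log(1/\varphi)$. Dominated convergence finishes the proof. ∎

Finally, we need an estimate for a logarithmic cutoff, a real-variable analogue of the factors used in [SS]. Put $\psi(t)=\min(t_+,t_+^2)$. This function is nondecreasing and satisfies $\psi(s+t)\le4\psi(s)+4\psi(t)$.

**Lemma 4.** *Let $n\ge1$, $0<\varepsilon\le1$, $s>0$, $S=2^{\varepsilon n/4}s$ and $z\in\mathbb T$. Define*
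$$\beta(x)=\max\Big(2^{-n},\ \min\Big(1,\frac{\log^+(|x-z|/s)}{\log(S/s)}\Big)\Big),\qquad \tau_\beta(x)=\beta(x)^3\int\psi\Big(\log\frac{\beta(x)}{\beta(y)}\Big)\frac{dy}{|x-y|^2}.$$
*Then $\tau_\beta(x)=0$ for $|x-z|\le s$, and otherwise*
$$\tau_\beta(x)\lesssim\frac1{\varepsilon^3n^2}\,\frac{\min(|x-z|,S)}{|x-z|^2}.$$

*Proof.* Only points $y$ with $\beta(y)<\beta(x)$ contribute, and these exist only if $|x-z|>s$. Let $\Lambda=\log(S/s)\asymp\varepsilon n$ and $r=\min(|x-z|,S)$. For a contributing $y$ we have $|y-z|<r$, and
$$\beta(x)-\beta(y)\le\Delta/\Lambda,\qquad\text{where }\Delta=\log(r/|y-z|).$$

If $\beta(y)\ge\beta(x)/2$, then $\beta(x)^2\psi\le4(\Delta/\Lambda)^2$. Otherwise $\beta(x)\le2\Delta/\Lambda$ and $\psi\le n$. In both cases
$$\beta(x)^3\psi\lesssim\varepsilon^{-3}n^{-2}(\Delta^2+\Delta^3).$$
Now use $|x-y|\ge|x-z|\,(1-|y-z|/r)$ and
$$\int_0^1\frac{\log^2(1/w)+\log^3(1/w)}{(1-w)^2}\,dw<\infty.\qquad∎$$

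## 4. The minorant theorem

Put $n_k=2^k$ and $\ell_k=2^{-n_k}$, so that $\ell_{k+1}=\ell_k^2$.

**Proposition 5.** *Let $0<\alpha\le1$ and $A\ge1$. Let $0\le H\le G\le1$ with $\log H\in L^1$, and put $u=\log(G/H)$. Suppose that $\mathcal E(H)$, $\mathcal C(G^{50})$ and $\|u\|_1$ are at most $A$, and that*
$$\int_Ju\le A|J|^\alpha\quad\text{for every arc }J\text{ with }H_J>|J|.\tag{T}$$
*Then for every $k_0\ge k_*(\alpha)$ there is a function $0\le b\le1$ such that*
$$\mathcal C\big((Hb)^{50}\big)\le C\big(1+\ell_{k_0}^{-2}\|u\|_1\big),\qquad\|\log b\|_p\le C_p2^{-k_0}\quad(1\le p<\infty).$$
*The constants depend only on $\alpha$ and $A$, and for $C_p$ also on $p$.*

The idea is the following. Carleson's integral can be much larger than the real energy only because of pairs of points between which $H$ drops sharply. A drop of fixed size between the scales $\ell_k$ and $\ell_k^L$ costs $H$ an energy of order at least $1/n_k$. That is also the cost of a cutoff which makes $H$ negligible there. Condition (T) controls the drops at finer scales.

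*Proof.* Implied constants may depend on $\alpha$ and $A$. Let $L=\lceil20/\alpha\rceil$ and $d_J=d_J(H)$. When $k\ge k_0$ is fixed, we write $n=n_k$ and $\ell=\ell_k$. Let $H_k(x)$ be the mean of $H$ over the arc of length $\ell^L$ containing $x$.

**Step 1: exceptional sets.** Call $J$ *rough* if $d_J>|J|^{\alpha/4}$. By (1), there are $O(\lambda^{-\alpha/2})$ rough arcs of length $\lambda$. Hence
$$\sum_{J\text{ rough},\ |J|\le\ell^L}|J|^\alpha\lesssim\ell^{L\alpha/2}\le\ell^{10}.$$
Let $T_k$ be the union of the arcs in this sum, and let $T_k'=T_k\cap\{H_k>2\ell\}$.

Take $k_*$ so large that $\sum_{j\ge0}(2^{-j}\ell^L)^{\alpha/4}\le\ell$. Telescoping gives $|H-H_k|\le\ell$ a.e. off $T_k$.

If $y\in T_k'$, let $J$ be the largest rough arc of length at most $\ell^L$ containing $y$. Telescoping gives $H_J\ge H_k(y)-\ell>\ell\ge|J|$. So (T) applies to $J$. We conclude that
$$|T_k|+\int_{T_k'}u\lesssim\ell^{10},\tag{5}$$
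$$|H-H_k|\le\ell\ \text{ a.e. off }T_k,\qquad H_k\le H+2\ell\ \text{ a.e. off }T_k'.\tag{6}$$

**Step 2: counting drops.** For $\ell^{1/24}\le\varepsilon\le1$ put
$$r(\varepsilon)=\ell^{1/2}\varepsilon^{12}2^{\varepsilon n/4}.$$
Then $\ell\le r(\varepsilon)\le\ell^{1/4}$, and $r(\varepsilon')\ge(\varepsilon'/\varepsilon)^{12}r(\varepsilon)$ for $\varepsilon'\ge\varepsilon$.

A *level* is a power of two in $[\ell^{1/24},1/2]$. For each level $\varepsilon$ let
$$X_{k,\varepsilon}=\{x:\ H_k(x)\ge2\varepsilon,\text{ and }H_k(y)\le\varepsilon\text{ for some }y\text{ with }|x-y|\le r(\varepsilon)\}.$$
Let $N_{k,\varepsilon}$ be a maximal $r(\varepsilon)$-separated subset of $X_{k,\varepsilon}$. We claim that
$$\#N_{k,\varepsilon}\lesssim\varepsilon^{-2}n\,e_k,\qquad e_k=\sum_{\ell^L\le|J|\le2\ell^{1/4}}d_J^2.\tag{7}$$

Let $z\in N_{k,\varepsilon}$, with corresponding point $y$. Consider the arcs containing $z$ or $y$ whose lengths lie in $[\ell^L,2r(\varepsilon))$. There are $O(n)$ of them, and the largest one containing $z$ equals or adjoins the largest one containing $y$. Therefore
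$$\varepsilon\le H_k(z)-H_k(y)\le2\sum d_J,$$
the sum being over these arcs. By Cauchy–Schwarz, $\varepsilon^2\lesssim n\sum d_J^2$.

All these arcs lie within $3r(\varepsilon)$ of $z$. So each arc is used for $O(1)$ points of $N_{k,\varepsilon}$, which proves (7). Each arc also occurs in $O(1)$ of the sums $e_k$, so $\sum_ke_k\lesssim1$.

**Step 3: the function $b$.** To every $k\ge k_0$, every level $\varepsilon$ and every $z\in N_{k,\varepsilon}$, attach the cutoff $\beta$ of Lemma 4 with $n=n_k$ and $s=r(\varepsilon)$. Its outer radius satisfies $S\le r(2\varepsilon)\le\ell^{1/4}$. Let $b$ be the infimum of $1$ and all these cutoffs, and put $h=Hb$. By maximality of $N_{k,\varepsilon}$,
$$b\le\ell_k\quad\text{on }X_{k,\varepsilon}.\tag{8}$$

By (7), there are $O(n\ell^{-1/12})$ cutoffs of generation $k$. They differ from $1$ on a set of measure $O(n\ell^{1/6})$, and each is at least $2^{-n}$. Hence
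$$\|\log b\|_p\lesssim\sum_{k\ge k_0}n_k(n_k\ell_k^{1/6})^{1/p}\le C_p2^{-k_0}.$$
Moreover, at almost every point only finitely many cutoffs differ from $1$.

For a cutoff with data $(k,\varepsilon,z)$ we claim that
$$h(x)\lesssim\varepsilon\,(1+|x-z|/S)^{1/12}\quad\text{for a.e. }x\notin T_k.\tag{9}$$
Let $\varepsilon'$ be the least power of two that is at least $2\varepsilon(1+|x-z|/S)^{1/12}$. We may assume $\varepsilon'\le1/2$, since $h\le1$. Choose $y$ with $|y-z|\le s$ and $H_k(y)\le\varepsilon$. Then
$$r(\varepsilon')\ge(\varepsilon'/2\varepsilon)^{12}r(2\varepsilon)\ge S+|x-z|\ge|x-y|.$$
If $H_k(x)\ge2\varepsilon'$, then $x\in X_{k,\varepsilon'}$, and (8) gives $h(x)\le\ell\le\varepsilon'$. Otherwise (6) gives $h(x)\le3\varepsilon'$. This proves (9).

**Step 4: the cost of the cutoffs.** For $s>t>0$ we have $\Phi(s^{50},t^{50})\asymp s^{100}\psi(\log(s/t))$. Thus
$$\mathcal C(h^{50})\lesssim K(b)+K(H),\qquad K(F)=\iint h(x)^{100}\,\psi\Big(\log\frac{F(x)}{F(y)}\Big)\frac{dx\,dy}{|x-y|^2}.$$

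In $K(b)$, choose a cutoff $\beta$ attaining the infimum at $y$. Since $b(x)\le\beta(x)$ and $h^{100}\le h^6b^3$, we obtain
$$K(b)\le\sum_\beta\int h^6\tau_\beta .$$
By Lemma 4 and (9),
$$\int_{\mathbb T\setminus T_k}h^6\tau_\beta\lesssim\frac{\varepsilon^3}{n^2}\int_s^\infty\frac{\min(w,S)}{w^2}\Big(1+\frac wS\Big)^{1/2}dw\lesssim\frac{\varepsilon^3}{n^2}\Big(1+\log\frac Ss\Big)\lesssim\frac{\varepsilon^3}n .$$
By (7), these terms sum to $O\big(\sum_k\sum_\varepsilon\varepsilon\,e_k\big)=O(1)$.

On $T_k$ we use $\tau_\beta\lesssim\varepsilon^{-3}/s\le\ell^{-2}$. By (5), the remaining terms sum to $O\big(\sum_kn_k\ell_k^{-1/12}\ell_k^{8}\big)=O(1)$. Hence $K(b)\lesssim1$.

**Step 5: the cost of $H$.** Pairs with $H(y)\ge H(x)/16$ contribute $O(\mathcal E(H))$ to $K(H)$. For the other pairs, use
$$\log\frac{H(x)}{H(y)}\le\log\frac{G(x)}{G(y)}+u(y).$$
Since $h\le G$, we have $K(G)\lesssim\mathcal C(G^{50})\le A$. It remains to bound
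$$\iint_{H(y)<H(x)/16}\frac{h(x)^{100}u(y)}{|x-y|^2}\,dx\,dy .$$

The pairs with $|x-y|>\ell_{k_0}$ contribute at most $\ell_{k_0}^{-2}\|u\|_1$. Every other pair satisfies $\ell_k^2<|x-y|\le\ell_k$ for exactly one $k\ge k_0$. By (5), those with $x\in T_k$ or $y\in T_k'$ contribute $O(\ell_k^{-4}\ell_k^{10})$, which is summable in $k$.

For almost every remaining pair we claim that $h(x)\le16\ell^{1/24}$. We may suppose $H(x)>16\ell^{1/24}$. Choose the level $\varepsilon$ with $H(x)/8<\varepsilon\le H(x)/4$. For $k_*$ large we have $4\ell\le\varepsilon$, so (6) gives
$$H_k(x)\ge4\varepsilon-\ell\ge2\varepsilon,\qquad H_k(y)\le\varepsilon/2+2\ell\le\varepsilon.$$
Since $|x-y|\le\ell\le r(\varepsilon)$, we have $x\in X_{k,\varepsilon}$. Now (8) proves the claim.

For these pairs, therefore, $h(x)^{100}\lesssim\ell^4\le|x-y|^2$. Their total contribution, over all $k$, is $O(\|u\|_1)$. ∎

## 5. Proof of Theorem A

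**Necessity.** Let $h=|f|$. By (F1), $\int h^2V<\infty$. If $J\in\mathcal A_\Theta$, then $V\ge1/(128|J|)$ on $J$. Hence
$$h_J^2\le\rho(J):=128\int_Jh^2V .$$
So $\mathcal A_\Theta\subset\mathcal F^\sigma$ in Lemma 1. By that lemma, $\operatorname{Sat}_E(\mathcal A_\Theta)$ lies in a family whose series converges. This proves necessity in part 1.

For part 2, take $J=\mathbb T$ and $\lambda=2^{-m/4}$ in (3):
$$\sum_{|I|=2^{-m}}|I|\,c_{\mathcal A_\Theta,E}(I)\lesssim2^{-m/2}\sigma(\mathbb T)+|\{h<2^{1-m/4}\}|.$$
Multiply by $m^{p-1}$ and sum. The result is finite when $\log h\in L^p$.

**Sufficiency.** Apply Lemma 2 to $\operatorname{Sat}_E(\mathcal A_\Theta)$ in part 1, and to $\mathcal A_\Theta$ in part 2. Put $H=R_0$. Then $H\in\mathcal H$, $0\le H\le1$, and $H=0$ q.e. on $E$. We check the hypotheses of Proposition 5 with $G=1$.

In part 1, Lemma 2(b),(c) give $\log H\in L^1$. Suppose $|J|\le1/4$ and $H_J>|J|$. The first alternative in Lemma 2(d) is impossible, since it would give $H\le4|J|^2/3$ on $J$. So (T) holds with $\alpha=a$.

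In part 2, we have $\{H<4^{-n}/2\}\subset\{\eta_n<1/2\}$. Lemma 2(b) and the hypothesis then give $\log H\in L^p$. Hölder's inequality yields (T) with $\alpha=1-1/p$.

Next we show that $\int H^2V<\infty$. Constants may now depend on $\mu$. Fix $n$. There are $O(2^n)$ zeros with $1-|z|>2^{-n}$, and each contributes $O(1)$ to $\int\eta_n^2V$.

The rest of $\mu$ is carried by the boxes $Q_J$, where $J$ runs over the maximal members of $\{J\in\mathcal A_\Theta:|J|\le2^{-n}\}$. Indeed, each zero lies in a box with $|J|/2<1-|z|\le|J|$, and the dyadic derivative of $\mu_s$ is infinite $\mu_s$-almost everywhere.

For such a maximal $J$, either $|J|=2^{-n}$ or $\hat J\notin\mathcal A_\Theta$. In both cases $\mu(Q_J)\lesssim2^n|J|$. Also $\eta_n=0$ on $3J$, and $|e^{2\pi ix}-w|\gtrsim|x-y|$ for $x\notin3J$, $w\in Q_J$ and $y\in J$. Therefore
$$\int\eta_n^2V\lesssim2^n+2^n\sum_J\int_{\mathbb T}\int_J\frac{(\eta_n(x)-\eta_n(y))^2}{|x-y|^2}\,dy\,dx\lesssim4^n .$$
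By Minkowski's inequality, $H=\sum4^{-n}\eta_n$ belongs to $L^2(V\,dx)$.

Take $b$ from Proposition 5 and put $f=\Theta\,O_{(Hb)^{50}}$. Since $|f|\le H$ on $\mathbb T$, (F1) gives $f\in\mathcal D$, and (F3) gives $f=0$ q.e. on $E$. In part 2 we also have $\log|f|\in L^p$. ∎

## 6. Proof of Theorem B and its corollaries

Write $v=\log^+(1/|f|)$, $\mathcal A_t=\mathcal A_t(f)$ and $\mathcal F_t=\operatorname{Sat}_\emptyset(\mathcal A_t)$. The families $\mathcal F_t$ decrease to $\mathcal G(f)$. Throughout this section, Lemmas 1 and 2 are used with $E=\emptyset$.

### 6.1. Necessity

Conditions 1 and 2 hold for polynomial multiples of $f$ and survive limits in $\mathcal D$.

For condition 3, let $q\ne0$ be a polynomial and let $\varepsilon>0$. Apply Lemma 1 with $h=|qf|$ and $\rho(J)=\varepsilon|J|^2$. If $J\notin\mathcal F^\sigma$, then $h_J>\sqrt\varepsilon\,|J|$, and (4) gives
$$\int_Jv\le|J|\Big(\log^+\|q\|_\infty+\log^+\frac2{\sqrt\varepsilon\,|J|}+C_0\Big).$$
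This is at most $|J|^a$ when $|J|$ is small. So for all large $t$,
$$\mathcal A_t\subset\mathcal F^\sigma,\qquad\text{and hence}\qquad\mathcal F_t\subset\mathcal F^\sigma\cup\{J:|J|>\delta_*\}.\tag{10}$$

Letting $\varepsilon\to0$, we see that every ghost arc with $|J|\le\delta_*$ satisfies $h_J^2\le\mathcal C_J(h)$. Thus, for $g=qf$ and any finite disjoint family $\mathcal P$ of ghost arcs,
$$\sum_{J\in\mathcal P}(|g|_J)^2\le\mathcal C(|g|)+\delta_*^{-1}\|g\|_2^2\le C_a\|g\|_{\mathcal D}^2 .$$
The constant does not depend on $q$ or $\mathcal P$. So the inequality extends to every $g\in[f]$.

### 6.2. Sufficiency

Let $g\ne0$ satisfy conditions 1–3. Put
$$\varphi=\min(1,|f|)=e^{-v},\qquad\gamma=\max(\varphi,\min(1,|g|)),\qquad G=\gamma^9/8 .$$
Then $O_\varphi$ and $O_\gamma$ belong to $\mathcal D\cap H^\infty$, so $\mathcal C(G^{50})<\infty$. Also $\gamma=0$ q.e. on $\{\varphi=0\}$. Since $\gamma\le|f|+|g|$ and $f$ itself satisfies condition 3, there is $B<\infty$ such that
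$$\sum_{J\in\mathcal P}\gamma_J^2\le B\quad\text{for every disjoint family }\mathcal P\subset\mathcal G(f).\tag{11}$$

It suffices to prove that $O_G^{50}\in[O_\varphi]$. Indeed, (F2) then shows successively that $O_\gamma$, $O_{\min(1,|g|)}$, $O_{|g|}$ and $g$ belong to $[O_\varphi]=[O_{|f|}]$. Hence $g\in[O_{|f|}]\cap\Theta H^2=[f]$.

The families $\mathcal F_t$ are the same for $f$ and $O_\varphi$. Apply (10) to $O_\varphi$ with $q=1$ and $\varepsilon=1$. Together with Lemma 1, this gives $t_0$ such that
$$W_{\mathcal F_{t_0},\emptyset}(\mathbb T)<\infty,\qquad \varphi_J^2\le\mathcal C_J(\varphi)+|J|^2\quad(J\in\mathcal F_{t_0},\ |J|\le\delta_*).\tag{12}$$

Fix $m\ge1$. We construct a function $H$ to which Proposition 5 applies. **All implied constants below are independent of $m$.**

**Step 1: four choices, in this order.**

(i) Choose $M>m$ such that
$$M\,|\{\gamma\le2^{-M/4}\}|+\sum_{|I|<2^{-M}}|I|\,c_{\mathcal F_{t_0},\emptyset}(I)\le2^{-m}.\tag{13}$$
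This is possible by (12) and because $\log\gamma\in L^1$.

(ii) By Lemma 3, choose $\gamma'$ with $\|\gamma-\gamma'\|_2^2\le2^{-M}$.

(iii) Choose $t\ge\max(t_0,m)$ such that
$$\sum_{J\in\mathcal P}(\gamma'_J)^2\le B+1\quad\text{for every disjoint family }\mathcal P\subset\mathcal F_t.\tag{14}$$
To see that this is possible, note first that the ghost arcs contribute at most $B$, by (11). The other members of $\mathcal F_t$ have length at most $\delta(t)$, where $\delta(t)\to0$ as $t\to\infty$. By (12), for large $t$ they contribute at most
$$\|\gamma'/\varphi\|_\infty^2\Big(\iint_{|x-y|\le\delta(t)}\frac{\Phi(\varphi(x),\varphi(y))}{|x-y|^2}\,dx\,dy+\delta(t)\Big),$$
which tends to zero.

(iv) By Lemma 3 again, choose $\gamma''$ with $\|\log(\gamma/\gamma'')\|_1\le2^{-t}$.

**Step 2: the function $H$.** For $m\le n\le M$ let $\mathcal P_n$ be the set of maximal members of $\{J\in\mathcal F_t:|J|\le2^{-n}\}$. Define
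$$\xi_n=\Big(\gamma'-2\sum_{|J|\le2^{-n}}d_J(\gamma')\chi_J-\sum_{J\in\mathcal P_n}\gamma_J'\chi_J\Big)_+ .$$
By (1), (2), (14) and choice (ii),
$$0\le\xi_n\le1,\qquad\mathcal E(\xi_n)\lesssim1,\qquad\|\gamma-\xi_n\|_2^2\lesssim2^{-n}.\tag{15}$$

For a.e. $x\in3J$, telescoping gives
$$\gamma'(x)\le\gamma'_J+d_J(\gamma')+\sum_{I\ni x,\ |I|\le|J|}d_I(\gamma').$$
Thus $\xi_n=0$ a.e. on $3J$ for $J\in\mathcal P_n$, and hence for every $J\in\mathcal F_t$ with $|J|\le2^{-n}$.

Take $R_m$ from Lemma 2, applied to $\mathcal F_t$, and put
$$Y=\xi_m+\sum_{m<n\le M}4^{-n}\xi_n+R_m,\qquad H=\min(G,\gamma'',Y).$$
Then $\mathcal E(H)\lesssim1$ and $H/\varphi\in L^\infty$. Moreover,
$$H\le Y\le|J|^2\ \text{ a.e. on }3J\qquad(J\in\mathcal F_t,\ |J|\le2^{-m}).\tag{16}$$
The function $u=\log(G/H)$ satisfies $u\le u_1+u_2$, where
$$u_1=\log(\gamma/\gamma'')\le v,\qquad u_2=\log^+(G/Y)\le\log(1/R_m).$$

**Step 3: $\|u\|_1\lesssim2^{-m/4}$.** By (iv), $\|u_1\|_1\le2^{-m}$. To estimate $u_2$, put
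$$B_n=\{\gamma>2^{-n/4},\ \xi_n<\gamma/2\},\qquad\Omega=B_M\cup\{\gamma\le2^{-M/4}\}.$$
By (15), $|B_n|\lesssim2^{-n/2}$.

For $x\notin\Omega$, let $n$ be the least index in $[m,M]$ with $\gamma(x)>2^{-n/4}$ and $\xi_n(x)\ge\gamma(x)/2$. If $n=m$, then $Y(x)\ge\gamma(x)/2\ge G(x)$, so $u_2(x)=0$. If $n>m$, then $Y(x)\ge4^{-n}\gamma(x)/2$, and minimality leaves two cases:

- $\gamma(x)\le2^{-(n-1)/4}$. Then $G(x)\le4^{-n}\gamma(x)/2$, so $u_2(x)=0$.
- $x\in B_{n-1}$. Then $u_2(x)\le n\log4$.

On $\Omega$, use Lemma 2(c) with $k=M$, followed by Lemma 2(b). Since $\mathcal F_t\subset\mathcal F_{t_0}$, (13) gives
$$\|u_2\|_1\lesssim\sum_{n\ge m}n2^{-n/2}+2^{-m}\lesssim2^{-m/4}.$$

**Step 4: condition (T), with $\alpha=\min(a,1/4)$.** If $|J|>2^{-m-2}$, Step 3 gives $\int_Ju\lesssim|J|^{1/4}$.

Now let $|J|\le2^{-m-2}$ and $H_J>|J|$. By (16), the first alternative in Lemma 2(d) is impossible. Hence $\int_Ju_2\lesssim|J|^a$.

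Again by (16), $J\notin\mathcal F_t$, and so $J\notin\mathcal A_t$. If $|J|\le2^{-t}$, this gives $\int_Ju_1\le\int_Jv\le|J|^a$. If $|J|>2^{-t}$, then $\int_Ju_1\le2^{-t}\le|J|^a$ by (iv). This proves (T).

**Step 5: the limit.** Choose $k_0=k_0(m)\to\infty$ so slowly that $\ell_{k_0}^{-2}2^{-m/4}$ stays bounded. Let $b$ be given by Proposition 5, and put $F_m=O_{(Hb)^{50}}$.

By (F1), the sequence $(F_m)$ is bounded in $\mathcal D$. Each $F_m/O_\varphi$ is an outer function with bounded boundary modulus, so $F_m\in[O_\varphi]$ by (F2). Finally,
$$\|\log(Hb)-\log G\|_1\le\|u\|_1+\|\log b\|_1\to0 .$$
Thus $F_m\to O_G^{50}$ pointwise in the disc, and hence weakly in $\mathcal D$. Therefore $O_G^{50}\in[O_\varphi]$, as required.

The last sentence of Theorem B follows because every invariant subspace is singly generated [R, RSh]. ∎

### 6.3. The corollaries

*Proof of Corollary C.* Theorem B with $g=1$ gives sufficiency, and the necessity of the first two conditions. It remains to show that a cyclic $f$ has no ghost arc.

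Fix an arc $J_0$. In §6.1, take $qf$ so close to $1$, and $\varepsilon$ so small, that

- $\sigma(\mathbb T)<\min(1/4,\,1/(4C_0))$;
- $h_J\ge1/2$ for $J=J_0$ and for every $J$ with $|J|>\delta_*$.

By (4), the arcs longer than $\delta_*$ satisfy $W_{\mathcal F^\sigma,\emptyset}(J)\le|J|\le|J|^a$. So $\mathcal F^\sigma$ itself is saturated. By (10) it contains $\mathcal A_t$ for large $t$, and hence contains $\mathcal G(f)$. But it does not contain $J_0$. ∎

*Proof of Corollary D.* By Hölder's inequality, the $L^p$ hypothesis implies the second hypothesis. Choose $a<\min(\alpha,1)$. Then $\mathcal A_t(f)=\emptyset$ for large $t$. The empty family is $\emptyset$-saturated, so $\mathcal G(f)=\emptyset$. Now apply Theorem B. ∎

## 7. Saturation cannot be omitted

We construct a Blaschke sequence for which the unsaturated series converges, but on which no nonzero function of $\mathcal D$ vanishes.

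Take $a=1/2$. For $j\ge3$ put
$$L_j=[2^{-j},2^{1-j}),\qquad d=2^j,\qquad k=4^d,\qquad m=2^{k-d}.$$
Divide $L_j$ into arcs $P$ of length $2^{-d}$. In each $P$ choose arcs $I_P\subset J_P\subset P$ with $|J_P|=4^{-d}$ and $|I_P|=2^{-k}$. For every arc $J\subset I_P$ of length $2^{-k-m}$, place one zero of modulus $1-|J|$ over its midpoint.

These zeros form a Blaschke sequence. Its family $\mathcal A_\Theta$ consists exactly of the arcs $J\subset I_P$ with $|J|\ge2^{-k-m}$.

*The unsaturated series converges.* The arcs inside one $P$ contribute at most $(m+1)|I_P|+2|P|\le4|P|$. For a larger arc $I\subset L_j$, spread unit weight evenly over each chain of arcs $J$ with $I_P\subset J\subsetneq P$. This gives $c(I)\le2^d/(k-d)$, so these larger arcs contribute at most $d2^d|L_j|/(k-d)\le|L_j|$. The arcs $[0,2^{-i})$ contribute at most $2$ in total.

*The saturated series diverges.* We have $W(J_P)\ge(m+1)|I_P|>|J_P|^{1/2}$, so saturation adds every $J_P$. Let $I\subset L_j$ contain $N\ge d$ arcs $P$. For $J\subset I$, let $\nu_J$ be the proportion of the corresponding arcs $J_P$ that lie in $J$. Averaging the $N$ constraints gives $\sum w_J\nu_J\ge1$, while $\sum\nu_J^2\le2+d/N\le3$. Hence $c(I)\ge1/3$. So each $L_j$ contributes at least $(2^j-2j)2^{-j}/3$, and the series diverges.

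By Theorem A, no nonzero function of $\mathcal D$ vanishes on this sequence.
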